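\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\theoremstyle{definition}
\newtheorem{exm}[lem]{Example}
\newtheorem{defi}[lem]{Definition}
\numberwithin{equation}{section}

\newcommand{\vp}{\varepsilon}
\newcommand{\cl}[1]{{\mathcal{#1}}}
\newcommand{\bb}[1]{{\mathbb{#1}}}
\newcommand{\Puk}{\operatorname{Puk}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\HS}{{\mathrm{HS}}}
\newcommand{\II}{{\mathrm{II}}_1}

\begin{document}

\title{SIMPLE MASAS IN McDUFF FACTORS\\ AND CROSSED PRODUCTS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A maximal abelian self-adjoint subalgebra (masa) $A$ of a type $\II$ factor
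$M$ is called simple if $A$ and $JAJ$ together generate a masa of
$B(L^2(M))$, or equivalently if the Puk\'anszky invariant of $A$ is $\{1\}$.
We prove that every separable McDuff factor has a simple masa. In particular
$L(\bb F_2)\ovt R$ has one, although it has no Cartan masa and $L(\bb F_2)$
has no simple masa. This removes the hypothesis from a theorem of White, and
shows that every nonempty subset of $\bb N\cup\{\infty\}$ is a Puk\'anszky
invariant in every separable McDuff factor.

We obtain simple masas, more generally, in all separable factors that have an
irreducible regular McDuff subfactor, among them all crossed products of the
hyperfinite factor $R$ by outer actions. Each of these factors is the
$\|\cdot\|_2$-closed span of the product of two masas.
\end{abstract}

\section{Introduction}\label{sec1}

Let $A$ be a maximal abelian self-adjoint subalgebra (masa) of a separable
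type $\II$ factor $M$, and let $J$ be the canonical involution on $L^2(M)$.
The left and right actions of $A$ generate an abelian von Neumann algebra
$\cl A=(A\cup JAJ)''$. The multiplicities with which $\cl A$ acts on
$L^2(M)\ominus L^2(A)$ make up the Puk\'anszky invariant
$\Puk(A)\subseteq\bb N\cup\{\infty\}$, \cite{Puk}. When $\Puk(A)=\{1\}$, which
happens exactly when $\cl A$ is maximal abelian in $B(L^2(M))$, the masa is
called \emph{simple}. In the terminology of \cite{P19}, $A$ is then an s-MASA
and $M$ is s-thin. This paper concerns the problem of which factors have
simple masas.

Cartan masas are simple, \cite{FM}. In the other direction, free entropy shows
that the free group factors have no simple masas, \cite{Ge}, and no masas of
bounded multiplicity, \cite{D}. Popa characterized the existence of a simple
masa by a local approximation property, \cite{P19}. He asked whether a factor
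without Cartan masas could have one, and put forward crossed products of the
hyperfinite factor $R$ as candidates. Krogager and Vaes, \cite{KV}, answered
the question by a different route, using specially chosen operator-valued
semicircular systems.

The problem has remained open for McDuff factors, those for which
$M\cong M\ovt R$. Dykema, Sinclair and Smith, \cite{DSS}, realized all sets
containing $\infty$ as Puk\'anszky invariants in $R$ and in the free group
factors. White, \cite{W}, realized these sets in every McDuff factor, and
realized all nonempty sets in those McDuff factors \emph{which have a simple
masa}. To our knowledge it was not known whether this hypothesis holds even in
$L(\bb F_2)\ovt R$. That factor has no Cartan masa, \cite{OP}, while the
entropy arguments do not apply to it. Our main objective is to show that the
hypothesis is always satisfied. We prove, in Theorem \ref{thm5.3}, that any
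irreducible regular McDuff subfactor $N$ of $M$ contains a simple masa of $M$.
The case $N=M$ covers all McDuff factors, and the case $N=R$ covers all crossed
products of $R$ by outer actions.

Our proof has features in common with \cite[Section 3]{DSS}. There the Hilbert
space of a free product is written as a sum of tensor products, and the
multiplicity of a direct sum of masas is computed one corner at a time. In
\cite{DSS} the extra tensor factors force the multiplicity to be infinite. We
use them for the opposite purpose. A letter placed at a random position in a
long free word is almost invisible in that word. Consequently the information
that distinguishes it from other letters is carried by the finite set which
indexes the words, and in a McDuff factor this set can be placed in a matrix
algebra commuting with all the letters.

In the second section we measure how far two vectors are from being
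proportional in the corners cut out by two partitions of the identity. A simple
masa exists if this quantity can always be made small by refinement. The masa
is built as a limit of partitions, following \cite{P81,P19}.

In the third section we prove the estimate on free words. Hiding one tensor
factor at a random place among many others is a familiar device in quantum
information theory, where it underlies port-based teleportation, \cite{IH,BK},
and the convex split lemma, \cite{ADJ}.

The fourth section is finite dimensional. It shows how to recover the
information stored in a matrix algebra using only one partition on the left and
one on the right. The argument is Vaidman's protocol for instantaneous
measurement of nonlocal variables, \cite{Va}. We include a proof because we
need a version which uses only projections and tracial auxiliary algebras.

The fifth section combines these results to prove the main theorem, and the
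last contains its consequences for the Puk\'anszky invariant and some examples.

Apart from ultrapowers, all von Neumann algebras have separable preduals, and
all groups are countable and discrete. Traces are denoted by $\tau$, and
$\omega$ is a fixed free ultrafilter on $\bb N$. A subfactor $N\subseteq M$ is
\emph{irreducible} if $N'\cap M=\bb C1$, and \emph{regular} if its unitary
normalizer $\cl N_M(N)$ generates $M$. Background on free products can be found
in \cite{VDN}. The main proof relies on two theorems of Popa about an
irreducible inclusion $N\subseteq M$ of separable type $\II$ factors:
\begin{itemize}
\item[(P1)] $N$ contains a masa of $M$, \cite{P81};
\item[(P2)] $N^\omega$ contains a Haar unitary which is free from $M$ in
$M^\omega$, \cite{P95}, \cite[Theorem 0.1]{P14}.
\end{itemize}

\section{Partitions and multiplicity}\label{sec2}

A \emph{partition} in a von Neumann algebra is a finite set of nonzero
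orthogonal projections with sum $1$. A partition $P'$ \emph{refines} $P$ if
each member of $P'$ lies under a member of $P$. For vectors $\xi,\eta$ in a
Hilbert space we write
\begin{equation}\label{eq2.1}
\|\xi\wedge\eta\|=\big(\|\xi\|^2\|\eta\|^2-|\langle\xi,\eta\rangle|^2\big)^{1/2}
=\|\xi\|\,\min_{c\in\bb C}\|\eta-c\xi\|
\end{equation}
for the norm in the exterior square. Given partitions $P,Q$ in a finite von
Neumann algebra $M$ with a faithful normal trace, and $x,y\in L^2(M)$, put
\[
\Delta_{P,Q}(x,y)=\sum_{p\in P,\,q\in Q}\|pxq\wedge pyq\|,\qquad
\beta_{P,Q}(x,y)=\sum_{p\in P,\,q\in Q}\|pxq\|_2\|pyq\|_2 .
\]
Then $\Delta_{P,Q}$ is symmetric, is a seminorm in each variable, and is
unchanged when a multiple of $x$ is added to $y$. The Cauchy--Schwarz
inequality gives
\begin{equation}\label{eq2.2}
\Delta_{P,Q}(x,y)\le\beta_{P,Q}(x,y)\le\|x\|_2\|y\|_2 .
\end{equation}

\begin{lem}\label{lem2.1}
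Let $P'$ and $Q'$ refine $P$ and $Q$ respectively. For $p\in P$ and $q\in Q$,
\[
\sum_{p'\le p,\ q'\le q}\|p'xq'\wedge p'yq'\|\le\|pxq\wedge pyq\| .
\]
In particular, $\Delta_{P',Q'}\le\Delta_{P,Q}$.
\end{lem}

\begin{proof}
For each $c\in\bb C$, the left side is at most
\[
\sum_{p'\le p,\ q'\le q}\|p'xq'\|_2\|p'(y-cx)q'\|_2
\le\|pxq\|_2\|p(y-cx)q\|_2 .
\]
Now minimize over $c$ and use \eqref{eq2.1}.
\end{proof}

For the remainder of the section, $N\subseteq M$ is an irreducible inclusion of
type $\II$ factors.

\begin{lem}\label{lem2.2}
Let $(P_n)$ be a sequence of partitions in $M$, each refining its predecessor,
and let $A$ be the von Neumann algebra that they generate. If
$\Delta_{P_n,P_n}(x,y)\to0$ for all $x,y$ in a dense subset of $L^2(M)$, then
$A$ is a simple masa in $M$.
\end{lem}

\begin{proof}
By \eqref{eq2.2} the convergence holds for all $x,y\in L^2(M)$. Suppose that
$\cl A=(A\cup JAJ)''$ is not maximal abelian. Then $\cl A'$ is not abelian, so
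it contains a nonzero partial isometry $v$ whose initial and final projections
are orthogonal. Let $x$ be a unit vector in the initial space and let $y=vx$.
For $p,q\in P_n$, the vector $pxq$ lies in the initial space and
$pyq=v(pxq)$. These two vectors are thus orthogonal and of equal norm, whence
$\Delta_{P_n,P_n}(x,y)=1$ for all $n$. This contradiction shows that
$\cl A'=\cl A$. If $z\in A'\cap M$, then $z\in\cl A'=\cl A$, so the image of
the trace vector under $z$ lies in $L^2(A)$. Hence $z\in A$, and $A$ is a masa.
\end{proof}

\begin{defi}
A pair $(x,y)$ of vectors in $L^2(M)$ is \emph{$N$-reducible} if, for all
partitions $P,Q$ in $N$ and all $\vp>0$, there are refinements $P'$ of $P$ and
$Q'$ of $Q$ in $N$ such that $\Delta_{P',Q'}(x,y)<\vp$.
\end{defi}

\begin{rem}\label{rem2.4}
(i) For fixed $x$, the vectors $y$ for which $(x,y)$ is $N$-reducible form a
closed subspace. This follows from \eqref{eq2.2} and Lemma \ref{lem2.1} by
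making successive refinements. By symmetry, if all pairs from a total subset of
$L^2(M)$ are $N$-reducible, then all pairs are.

(ii) Let $x,y\in M$, and let $P',Q'$ be partitions in $N^\omega$ which refine
partitions $P,Q$ in $N$. By lifting orthogonal projections in each of the
algebras $pN^\omega p=(pNp)^\omega$, we may represent $P'$ and $Q'$ by
sequences of refinements $P_n'$ and $Q_n'$ of $P$ and $Q$ in $N$. Then
$\Delta_{P',Q'}(x,y)=\lim_\omega\Delta_{P'_n,Q'_n}(x,y)$, and likewise for
$\beta$. It is therefore enough to find refinements in $N^\omega$.
\hfill$\square$
\end{rem}

The definition allows different refinements on the two sides, whereas Lemma
\ref{lem2.2} requires the same one. The next result closes this gap.

\begin{prop}\label{prop2.5}
If every pair of vectors in $L^2(M)$ is $N$-reducible, then $N$ contains a
simple masa of $M$.
\end{prop}

\begin{proof}
Fix $x,y\in L^2(M)$ and a partition $P$ in $N$. Let $\alpha$ be the infimum of
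$\Delta_{P',P'}(x,y)$ over the refinements $P'$ of $P$ in $N$. We first show
that $\alpha=0$. Given $\vp>0$, choose a refinement $P_1$ with
$\Delta_{P_1,P_1}(x,y)<\alpha+\vp$.

Applying (P1) to $pNp\subseteq pMp$ for each $p\in P_1$, we obtain a masa $B$
of $M$ with $P_1\subseteq B\subseteq N$. Let $P_2$ run through an increasing
sequence of refinements of $P_1$ which generates $B$. The trace preserving
conditional expectations onto the relative commutant of $P_2$ in $M$ and onto
the span of $P_2$ both converge strongly on $L^2(M)$ to the expectation onto
$B$. Write $\sum_pc_pp$ and $\sum_pc'_pp$ for the expectations of $x$ and $y$
onto the span of $P_2$. Then $\sum_p\|pxp-c_pp\|_2^2\to0$ and
$\sum_p\|pyp-c_p'p\|_2^2\to0$. Since
\[
\|pxp\wedge pyp\|\le\|pxp-c_pp\|_2\|pyp\|_2+\|c_pp\|_2\|pyp-c_p'p\|_2,
\]
we may fix $P_2$ so that $\sum_{p\in P_2}\|pxp\wedge pyp\|<\vp$.

Divide $P_2$ into two classes by independent fair coin tosses. For $p\ne q$,
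the probability that $p$ is in the first class and $q$ in the second is $1/4$.
Hence there is a division for which, if $e$ is the sum of the first class,
$x_0=ex(1-e)$ and $y_0=ey(1-e)$, we have
\[
\Delta_{P_2,P_2}(x_0,y_0)\ge\tfrac14\big(\Delta_{P_2,P_2}(x,y)-\vp\big).
\]
By hypothesis there are refinements $P',Q'$ of $P_2$ in $N$ with
$\Delta_{P',Q'}(x_0,y_0)<\vp$. Let $P_3$ consist of the members of $P'$ under
$e$ and the members of $Q'$ under $1-e$. The terms of $\Delta_{P_3,P_3}(x,y)$
from the corner $eL^2(M)(1-e)$ have sum $\Delta_{P',Q'}(x_0,y_0)$. Applying
Lemma \ref{lem2.1} to the other three corners, we find that
\begin{align*}
\alpha\le\Delta_{P_3,P_3}(x,y)
&\le\Delta_{P_2,P_2}(x,y)-\Delta_{P_2,P_2}(x_0,y_0)+\vp\\
&\le\tfrac34(\alpha+\vp)+\tfrac54\vp .
\end{align*}
Thus $\alpha\le8\vp$, and so $\alpha=0$.

Now let $(x_j)$ be a dense sequence in $L^2(M)$. Using what we have just proved
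and Lemma \ref{lem2.1}, we can choose successively finer partitions $P^{(n)}$
in $N$ with $\Delta_{P^{(n)},P^{(n)}}(x_i,x_j)<1/n$ for $i,j\le n$. They
generate a simple masa by Lemma \ref{lem2.2}.
\end{proof}

\section{Words in a free product}\label{sec3}

In this section $\cl M$ is a finite von Neumann algebra with a faithful normal
tracial state, $M$ is a von Neumann subalgebra, and $w\in\cl M$ is a Haar
unitary which is free from $M$. We write $H=L^2(M)$. The first lemma is a
variant of the decomposition in \cite[Lemma 3.1]{DSS}.

\begin{lem}\label{lem3.1}
For each $n\ge1$, the map
\[
x_1\otimes x_2\otimes\cdots\otimes x_n\mapsto x_1wx_2w\cdots wx_n,
\qquad x_j\in M,
\]
extends to an isometry of $H^{\otimes n}$ into $L^2(\cl M)$.
\end{lem}

\begin{proof}
For $L\subseteq\{1,\ldots,n\}$, let $H_L$ be the tensor product which has
$H\ominus\bb C1$ in the places from $L$ and $\bb C1$ elsewhere. Then
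$H^{\otimes n}=\bigoplus_LH_L$. If $L=\{j_1<\cdots<j_s\}$, an elementary tensor
in $H_L$ is sent to
\[
w^{j_1-1}x_{j_1}w^{j_2-j_1}x_{j_2}\cdots x_{j_s}w^{n-j_s},
\]
where each $x_{j_i}$ has trace zero; for $L=\emptyset$ the image of
$1\otimes\cdots\otimes1$ is $w^{n-1}$. After deleting any $w^0$ at the ends,
this is a reduced word. In the Hilbert space of the free product $M*\{w\}''$ it
is therefore the tensor product of its letters, \cite{VDN}. The powers of $w$
are orthonormal, and the exponents determine $L$. Thus the map is isometric on
each $H_L$, and the images of these spaces are mutually orthogonal.
\end{proof}

We denote the standard basis of $\ell^2(V)$ by $(\delta_v)_{v\in V}$. It is
important below that the unitaries $a_v$ and $b_v$ do not depend on $x$ or $y$.

\begin{prop}\label{prop3.2}
Let $u_1,\ldots,u_r$ be unitaries in $M$ with linear span $F$, and let
$\gamma>0$. There are a finite set $V$ with $|V|\ge2$, and unitaries
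$a_v,b_v$ $(v\in V)$ which are words in $u_1,\ldots,u_r,w$, such that the
vectors
\begin{equation}\label{eq3.1}
\Psi_z=|V|^{-1/2}\sum_{v\in V}\delta_v\otimes a_vzb_v\in\ell^2(V)\otimes
L^2(\cl M),\qquad z\in M,
\end{equation}
have the following property. If $x\in F$ and $y\in M$ are orthonormal in $H$,
then there is a projection $E$ on $\ell^2(V)$ with
\begin{equation}\label{eq3.2}
\|(E\otimes1)\Psi_x\|^2\ge1-\gamma,\qquad\|(E\otimes1)\Psi_y\|^2\le\gamma .
\end{equation}
\end{prop}

\begin{proof}
For $\xi,\eta\in H$, let $\theta_{\xi,\eta}$ be the operator
$\zeta\mapsto\langle\zeta,\eta\rangle\xi$. The operator
$\rho=r^{-1}\sum_{i=1}^r\theta_{u_i,u_i}$ is positive, has trace $1$, and has
range $F$. Let $C$ be the norm of the inverse of $\rho^{1/2}$ on $F$, and fix
$n\ge2$ with $Cn^{-1/2}\le\gamma$.

Let $V$ be the set of pairs $v=(j,c)$, where $1\le j\le n$ and $c$ is a map
from $\{1,\ldots,n\}\setminus\{j\}$ to $\{1,\ldots,r\}$. Thus $|V|=nr^{n-1}$.
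Define
\[
a_v=u_{c(1)}w\cdots u_{c(j-1)}w,\qquad b_v=wu_{c(j+1)}\cdots wu_{c(n)},
\]
where empty products are $1$. By Lemma \ref{lem3.1} we may identify $a_vzb_v$
with
\[
u_{c(1)}\otimes\cdots\otimes u_{c(j-1)}\otimes z\otimes u_{c(j+1)}
\otimes\cdots\otimes u_{c(n)}\in H^{\otimes n}.
\]
Define $T_z\colon\ell^2(V)\to H^{\otimes n}$ by
$T_z\delta_v=|V|^{-1/2}a_vzb_v$. Its Hilbert--Schmidt norm is $\|z\|_2$.

Now take $x$ and $y$ as in the statement. Summing over $c$ for each $j$ gives
\begin{equation}\label{eq3.3}
T_xT_y^*=\frac1n\sum_{j=1}^n\rho^{\otimes(j-1)}\otimes\theta_{x,y}\otimes
\rho^{\otimes(n-j)} .
\end{equation}
Choose $x'\in F$ with $\rho^{1/2}x'=x$, so that $\|x'\|_2\le C$, and let
\[
Y_j=(\rho^{1/2})^{\otimes(j-1)}\otimes\theta_{x',y}\otimes
(\rho^{1/2})^{\otimes(n-j)} .
\]
Since $\|\rho^{1/2}\|_\HS=1$, we have $\|Y_j\|_\HS\le C$. Since
$\Tr(\rho^{1/2}\theta_{x',y})=\langle x,y\rangle=0$, the operators $Y_j$ are
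mutually orthogonal in the Hilbert--Schmidt inner product. By \eqref{eq3.3},
$T_xT_y^*=(\rho^{1/2})^{\otimes n}\,n^{-1}\sum_jY_j$, so its trace norm
satisfies
\[
\|T_xT_y^*\|_1\le\Big\|\frac1n\sum_{j=1}^nY_j\Big\|_\HS\le Cn^{-1/2}\le\gamma .
\]

Let $h=(T_x^*T_x)^{1/2}$ and $k=(T_y^*T_y)^{1/2}$, so that
$\Tr(h^2)=\Tr(k^2)=1$. The polar decompositions of $T_x$ and $T_y$ show that
$\Tr(hk)\le\|T_xT_y^*\|_1\le\gamma$. Let $E_0$ be the support projection of the
positive part of $h^2-k^2$. The Powers--St{\o}rmer inequality
$\|h-k\|_\HS^2\le\|h^2-k^2\|_1$, \cite[Lemma 4.1]{PS}, gives
\begin{align*}
2-2\Tr(hk)&\le\Tr\big((h^2-k^2)(2E_0-1)\big)\\
&=2-2\Tr\big(h^2(1-E_0)\big)-2\Tr(k^2E_0).
\end{align*}
Hence $\|T_x(1-E_0)\|_\HS^2+\|T_yE_0\|_\HS^2\le\gamma$. If $E$ is the transpose
of $E_0$, then $(E\otimes1)\Psi_z=\sum_v\delta_v\otimes T_zE_0\delta_v$, which
has norm $\|T_zE_0\|_\HS$. This proves \eqref{eq3.2}.
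\end{proof}

\section{Partitions of matrix algebras}\label{sec4}

The projection $E$ of Proposition \ref{prop3.2} need not come from left and
right multiplications by partitions. Moreover, we will have a different
projection $E_{ik}$ for each corner, while the left partition may depend only
on $i$ and the right partition only on $k$. Both difficulties are overcome by
Vaidman's method of repeated teleportation, \cite{Va}.

Let $\Omega_m=m^{-1/2}\sum_j\delta_j\otimes\delta_j\in\bb C^m\otimes\bb C^m$.
By a \emph{pair} of dimension $m$ we mean a left and a right copy of $\bb C^m$,
together with this vector. A tensor product of pairs becomes a pair when the
left spaces are grouped together and the right spaces are grouped together.

Fix $d\ge2$ and index the basis of $\bb C^d$ by $\bb Z/d\bb Z$. Define
$X\delta_j=\delta_{j+1}$ and $Z\delta_j=e^{2\pi\sqrt{-1}\,j/d}\delta_j$, and
let $\cl W$ be the set of the $d^2$ unitaries $X^aZ^b$. These normalize the
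diagonal matrices and form an orthonormal basis of $L^2(\bb M_d)$. For a
unitary $u\in\bb M_d$, put $\Phi(u)=(u\otimes1)\Omega_d$. Then
$\{\Phi(us)\colon s\in\cl W\}$ is an orthonormal basis of
$\bb C^d\otimes\bb C^d$. If $[\xi]$ denotes the projection onto $\bb C\xi$,
expansion in the standard basis gives the teleportation identity of \cite{BBC}:
\begin{equation}\label{eq4.1}
\big([\Phi(u)]\otimes1\big)(\psi\otimes\Omega_d)=d^{-1}\,\Phi(u)\otimes u^*\psi,
\qquad\psi\in\bb C^d .
\end{equation}
Since $\Omega_d$ is symmetric, either half of a pair may serve as the middle
space in \eqref{eq4.1}.

\begin{lem}\label{lem4.1}
Let $I$ and $K$ be nonempty finite sets, let $E_{ik}\in\bb M_d$
$(i\in I,\ k\in K)$ be projections, and let $n\ge0$. There exist $m\ge1$,
partitions $F_i$ in $B(\bb C^m)$ and $G_k$ in $B(\bb C^m\otimes\bb C^d)$, and
sets $S_{ik}\subseteq F_i\times G_k$, such that
\begin{equation}\label{eq4.2}
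\Big|\sum_{(f,g)\in S_{ik}}\|(f\otimes g)(\Omega_m\otimes\psi)\|^2
-\|E_{ik}\psi\|^2\Big|\le(1-d^{-2})^n
\end{equation}
for all $i\in I$, $k\in K$ and unit vectors $\psi\in\bb C^d$.
\end{lem}

\begin{proof}
We use induction on $n$, for all choices of $I$, $K$ and $(E_{ik})$ at once.
For $n=0$, take $m=1$, trivial partitions and $S_{ik}=\emptyset$.

Assume the result for $n$. Choose unitaries $u_{ik}$ such that
$u_{ik}E_{ik}u_{ik}^*$ is diagonal. Let $I'=I\times\cl W^K$ and
$K'=K\times\cl W$. For $i'=(i,s)$, where $s=(s_l)_{l\in K}$, and $k'=(k,t)$,
define
\[
v_{i'k'}=s_k^*u_{ik}t^*,\qquad E'_{i'k'}=v_{i'k'}E_{ik}v_{i'k'}^* .
\]
The inductive hypothesis for this family provides $m'$, $F'_{i'}$, $G'_{k'}$
and $S'_{i'k'}$. When $t=1$, the projection $E'_{i'k'}$ is diagonal for every
$i'$. For such $k'$ we replace $G'_{k'}$ by
$\{1\otimes[\delta_j]\colon j\in\bb Z/d\bb Z\}$, and we replace $S'_{i'k'}$ by
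the set of all $(f,1\otimes[\delta_j])$ with $f\in F'_{i'}$ and
$[\delta_j]\le E'_{i'k'}$. The error in \eqref{eq4.2} for the primed family is
then $0$ when $t=1$, and is at most $(1-d^{-2})^n$ otherwise.

Take one pair $(L,R)$ of dimension $m'$ and, for each $l\in K$, two pairs
$(L_l,R_l)$ and $(L'_l,R'_l)$ of dimension $d$. Together they form a pair of
dimension $m=m'd^{2|K|}$. Let $R_*$ be the further copy of $\bb C^d$ which
contains $\psi$. Define
\[
\pi^i_s=\bigotimes_{l\in K}[\Phi(u_{il}^*s_l)]\ \text{ on }\
\bigotimes_{l\in K}(L_l\otimes L'_l),\qquad
\sigma^k_t=[\Phi(t)]\ \text{ on }\ R_*\otimes R_k ,
\]
and let
\[
F_i=\{\pi^i_s\otimes f\colon s\in\cl W^K,\ f\in F'_{(i,s)}\},\qquad
G_k=\{\sigma^k_t\otimes g\colon t\in\cl W,\ g\in G'_{(k,t)}\}.
\]
Here $f$ acts on $L$ and $g$ acts on $R\otimes R'_k$, while the members of
$G_k$ act as the identity on $R_l$ and $R_l'$ for $l\ne k$. These sets are
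partitions. Let $S_{ik}$ consist of those
$(\pi^i_s\otimes f,\sigma^k_t\otimes g)$ for which
$(f,g)\in S'_{(i,s),(k,t)}$.

Fix $i'=(i,s)$ and $k'=(k,t)$, and apply $\sigma^k_t$ and $\pi^i_s$ to
$\Omega_m\otimes\psi$. By \eqref{eq4.1}, $\sigma^k_t$ leaves the vector
$d^{-1}t^*\psi$ in $L_k$. By \eqref{eq4.1} again, the $k$th factor of $\pi^i_s$
then leaves $d^{-2}v_{i'k'}\psi$ in $R'_k$. Each other factor of $\pi^i_s$ is a
rank one projection on the left half of a pair of dimension $d^2$, and so
multiplies the norm by $d^{-1}$. The result is therefore
\[
\zeta\otimes(\Omega_{m'}\otimes v_{i'k'}\psi),
\]
where the second factor lies in $L\otimes R\otimes R_k'$, and $\zeta$ is a
vector in the remaining spaces with $\|\zeta\|^2=d^{-2|K|-2}$. This number is
the reciprocal of the number of choices of $(s,t)$. Thus the sum in
\eqref{eq4.2} is the average over $(s,t)$ of
\[
\sum_{(f,g)\in S'_{i'k'}}\|(f\otimes g)(\Omega_{m'}\otimes v_{i'k'}\psi)\|^2 .
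\]
This expression differs from
$\|E'_{i'k'}v_{i'k'}\psi\|^2=\|E_{ik}\psi\|^2$ by at most $(1-d^{-2})^n$, and
equals it when $t=1$. The latter case has probability $d^{-2}$, so the average
error is at most $(1-d^{-2})^{n+1}$.
\end{proof}

We now translate this into the form needed in the next section. Matrix algebras
carry their normalized traces.

\begin{prop}\label{prop4.2}
Let $V$ be a set with $d\ge2$ elements, let $E_{ik}$ $(i\in I,\ k\in K)$ be
finitely many projections on $\ell^2(V)$, and let $\gamma>0$. There are
$m\ge1$, partitions $F_i$ and $G_k$ in $D=B(\ell^2(V))\otimes\bb M_m$, and sets
$S_{ik}\subseteq F_i\times G_k$ with the following property. Write
$e_v=[\delta_v]\otimes1\in D$. For any Hilbert space $\cl H$ and any unit vector
$\Psi=d^{-1/2}\sum_v\delta_v\otimes\xi_v\in\ell^2(V)\otimes\cl H$, the unit
vector $\widetilde\Psi=\sum_ve_v\otimes\xi_v\in L^2(D)\otimes\cl H$ satisfies
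\begin{equation}\label{eq4.3}
\Big|\sum_{(f,g)\in S_{ik}}\|f\widetilde\Psi g\|^2
-\|(E_{ik}\otimes1)\Psi\|^2\Big|\le\gamma,\qquad i\in I,\ k\in K .
\end{equation}
\end{prop}

\begin{proof}
By expanding in an orthonormal basis of $\cl H$, it suffices to treat
$\cl H=\bb C$. Identify $V$ with $\bb Z/d\bb Z$, and write $\psi$ for
$\Psi\in\bb C^d$. We identify $L^2(D)$ with a pair of dimension $dm$ by
$z\mapsto(z\otimes1)\Omega_{dm}$. Left multiplication by $f$ becomes the action
of $f$ on the left space, right multiplication by $g$ becomes the action of the
transpose of $g$ on the right space, and
\[
\widetilde\Psi=\Big(\sum_v\psi(v)\,\delta_v\otimes\delta_v\Big)\otimes\Omega_m .
\]
The vectors $\chi_j=d^{-1/2}Z^j\sum_v\delta_v$, for $j\in\bb Z/d\bb Z$, form an
orthonormal basis of $\bb C^d$, and
\[
([\chi_j]\otimes1)\sum_v\psi(v)\,\delta_v\otimes\delta_v
=d^{-1/2}\chi_j\otimes Z^{-j}\psi .
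\]
Apply Lemma \ref{lem4.1} to the index sets $I\times\bb Z/d\bb Z$ and $K$ and
the projections $Z^{-j}E_{ik}Z^j$, with $(1-d^{-2})^n\le\gamma$. This gives
$m$, $F'_{(i,j)}$, $G'_k$ and $S'_{(i,j),k}$. Let $F_i$ consist of all
$[\chi_j]\otimes f$ with $f\in F'_{(i,j)}$, and let $G_k$ consist of the
transposes $g^{\mathrm t}$ for $g\in G'_k$, regarded as elements of $D$. Let
$S_{ik}$ be the set of all $([\chi_j]\otimes f,g^{\mathrm t})$ with
$(f,g)\in S'_{(i,j),k}$. Then \eqref{eq4.3} follows by averaging \eqref{eq4.2},
for the vectors $Z^{-j}\psi$, over $j$.
\end{proof}

\section{Construction of simple masas}\label{sec5}

Let $N\subseteq M$ be an irreducible inclusion of separable type $\II$ factors
with $N$ McDuff. Since $N\cong N\ovt R$, each finite subset of $N$ almost
commutes in $\|\cdot\|_2$ with a unital copy of any prescribed matrix algebra
$D$. A diagonal argument then shows that, for any $w\in N^\omega$, there is a
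unital copy of $D$ in $N'\cap N^\omega$ which commutes with $w$.

When $N=M$, the first of the next two lemmas applies to every pair of elements,
and the second is not needed.

\begin{lem}\label{lem5.1}
Let $x\in N$, and let $y\in M$ commute with $N'\cap N^\omega$. Then $(x,y)$ is
$N$-reducible.
\end{lem}

\begin{proof}
We may assume that $\|x\|,\|y\|\le1$. Let $P,Q$ be partitions in $N$ and let
$0<\vp<1$. After refining them, we may assume that $P$ contains projections
$p_i$ $(i\in I)$ and $Q$ contains projections $q_k$ $(k\in K)$, all equivalent
to one projection $p\in N$, and that the other members of $P$, and of $Q$, have
total trace less than $\vp$. By the Cauchy--Schwarz inequality, the terms of
$\Delta_{P,Q}(x,y)$ involving one of these other members have sum at most
$2\vp$. By Lemma \ref{lem2.1} this bound persists under refinement.

Choose partial isometries $s_i,t_k\in N$ with initial projection $p$ and final
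projections $p_i,q_k$ respectively. Put
\[
x_{ik}=s_i^*xt_k\in pNp,\qquad y_{ik}=s_i^*yt_k\in pMp .
\]
All of these elements commute with $N'\cap N^\omega$. Until the last paragraph
of the proof we work in $\cl M=pM^\omega p$ with its normalized trace.

By (P2), there is a Haar unitary $w\in pN^\omega p$ which is free from $pMp$.
Choose unitaries $u_1,\ldots,u_r\in pNp$ whose span contains every $x_{ik}$.
Let $\gamma=\vp^2/2$, and let $V$, $a_v$ and $b_v$ be given by Proposition
\ref{prop3.2} for the subalgebra $pMp$ of $\cl M$. Note that
$a_v,b_v\in pN^\omega p$. If $x_{ik}$ and $y_{ik}$ are linearly independent,
let $x_{ik}^\circ,y_{ik}^\circ$ be the orthonormal pair obtained from them, in
this order, by the Gram--Schmidt process. Let $E_{ik}$ be a projection
satisfying \eqref{eq3.2} for this pair. If they are dependent, put $E_{ik}=0$.
Proposition \ref{prop4.2} now supplies $D$, $F_i$, $G_k$ and $S_{ik}$.

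Embed $D$ unitally in $N'\cap N^\omega$ so that it commutes with $w$, and
multiply by $p$. Then $D$ is a unital subalgebra of $pN^\omega p$, and
$\cl M=D\otimes\cl C$ where $\cl C=D'\cap\cl M$. The algebra $\cl C$ contains
all of $a_v$, $b_v$, $x_{ik}$ and $y_{ik}$. Define unitaries in $pN^\omega p$ by
\[
a=\sum_{v\in V}e_v\otimes a_v,\qquad b=\sum_{v\in V}e_v\otimes b_v ,
\]
and partitions in $pN^\omega p$ by
\[
\widetilde F_i=\{a^*fa\colon f\in F_i\},\qquad
\widetilde G_k=\{bgb^*\colon g\in G_k\}.
\]
Suppose that $x_{ik}$ and $y_{ik}$ are independent, and let $z$ be
$x^\circ_{ik}$ or $y^\circ_{ik}$. Then $azb=\sum_ve_v\otimes a_vzb_v$ is the
vector $\widetilde\Psi_z$ which Proposition \ref{prop4.2} associates with
\eqref{eq3.1}, taking $\cl H=L^2(\cl C)$. Consequently
$\|(a^*fa)z(bgb^*)\|_2=\|f\widetilde\Psi_zg\|$. From \eqref{eq3.2} and
\eqref{eq4.3} we obtain
\begin{align*}
\sum_{(f,g)\notin S_{ik}}\|(a^*fa)x_{ik}^\circ(bgb^*)\|_2^2&\le2\gamma=\vp^2,\\
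\sum_{(f,g)\in S_{ik}}\|(a^*fa)y_{ik}^\circ(bgb^*)\|_2^2&\le2\gamma=\vp^2 .
\end{align*}
Applying the Cauchy--Schwarz inequality separately on $S_{ik}$ and on its
complement, we get
$\beta_{\widetilde F_i,\widetilde G_k}(x^\circ_{ik},y^\circ_{ik})\le2\vp$. Since
$\Delta$ is unchanged by adding a multiple of its first variable to its second,
\begin{equation}\label{eq5.1}
\Delta_{\widetilde F_i,\widetilde G_k}(x_{ik},y_{ik})
\le2\vp\,\|x_{ik}\|_2\|y_{ik}\|_2 .
\end{equation}
This also holds when $x_{ik}$ and $y_{ik}$ are dependent, for then the left
side is $0$.

Both sides of \eqref{eq5.1} scale in the same way with the trace, so the
inequality remains true for the trace of $M^\omega$. Form $P'$ from $P$ by
replacing each $p_i$ with the projections in $s_i\widetilde F_is_i^*$, and form
$Q'$ from $Q$ by replacing each $q_k$ with those in $t_k\widetilde G_kt_k^*$.
These are refinements in $N^\omega$, and
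\[
\Delta_{P',Q'}(x,y)\le2\vp+2\vp\sum_{i,k}\|p_ixq_k\|_2\|p_iyq_k\|_2\le4\vp .
\]
Remark \ref{rem2.4}(ii) completes the proof.
\end{proof}

The remaining case is that of an automorphism which moves central sequences, a
situation familiar from \cite{Co}.

\begin{lem}\label{lem5.2}
Suppose that $u\in\cl N_M(N)$ does not commute with $N'\cap N^\omega$. If
$x\in N$ and $y\in Nu$, then $(x,y)$ is $N$-reducible.
\end{lem}

\begin{proof}
Choose a projection $e\in N'\cap N^\omega$ such that $f=ueu^*$ differs from
$e$. Then $f\in N'\cap N^\omega$ and $\tau(f)=\tau(e)$, so $\tau(ef)<\tau(e)$.
Hence
\[
\kappa=\big(\tau(e)\tau(ef)\big)^{1/2}
+\big(\tau(1-e)\,\tau((1-e)(1-f))\big)^{1/2}<1 .
\]
Since $N$ is a factor, $\tau(zc)=\tau(z)\tau(c)$ for $z\in N$ and
$c\in N'\cap N^\omega$.

Given partitions $P,Q$ in $N$, form $P',Q'$ by cutting each member with $e$ and
$1-e$. For $p\in P$ and $q\in Q$, the element $pxq$ commutes with $e$. Thus
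$e(pxq)(1-e)=(1-e)(pxq)e=0$ and $\|e(pxq)e\|_2^2=\tau(e)\|pxq\|_2^2$. On the
other hand $pyq=zu$ for some $z\in N$, and so
\[
\|e(pyq)e\|_2^2=\|zefu\|_2^2=\tau(ef)\|pyq\|_2^2 .
\]
The same formulas hold with $1-e$ and $1-f$ in place of $e$ and $f$. It follows
that $\beta_{P',Q'}(x,y)=\kappa\,\beta_{P,Q}(x,y)$. By Remark
\ref{rem2.4}(ii), there are refinements in $N$ which multiply $\beta$ by at
most $(1+\kappa)/2$. This constant does not depend on $P$ and $Q$, so repetition
makes $\beta$, and hence $\Delta$, as small as we wish.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{thm5.3}
Let $M$ be a separable type $\II$ factor, and let $N\subseteq M$ be an
irreducible regular McDuff subfactor. Then $N$ contains a simple masa of $M$.
In particular, every separable McDuff type $\II$ factor has a simple masa.
\end{thm}

\begin{proof}
By regularity, the elements $zu$ with $z\in N$ and $u\in\cl N_M(N)$ form a
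total subset of $L^2(M)$. Take two of them, $x=z_1u_1$ and $y=z_2u_2$, and put
$u=u_2u_1^*$. The pair $(z_1,z_2u)$ is $N$-reducible, by Lemma \ref{lem5.1} if
$u$ commutes with $N'\cap N^\omega$ and by Lemma \ref{lem5.2} if it does not.
Since
\[
\Delta_{P,Q}(x,y)=\Delta_{P,\,u_1Qu_1^*}(z_1,z_2u),
\]
and conjugation by $u_1$ permutes the partitions in $N$ and preserves
refinement, $(x,y)$ is also $N$-reducible. By Remark \ref{rem2.4}(i) every pair
in $L^2(M)$ is $N$-reducible, and Proposition \ref{prop2.5} gives the masa. For
the last statement, take $N=M$.
\end{proof}

\section{Consequences and examples}\label{sec6}

We first determine the range of the Puk\'anszky invariant in all McDuff
factors.

\begin{cor}\label{cor6.1}
Let $M$ be a separable McDuff type $\II$ factor. Then every nonempty subset of
$\bb N\cup\{\infty\}$ is the Puk\'anszky invariant of a masa in $M$.
\end{cor}

\begin{proof}
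The main theorem of \cite{W} gives this conclusion for each separable McDuff
factor that has a simple masa, and Theorem \ref{thm5.3} supplies one.
\end{proof}

Ge and Popa, \cite{GP}, studied factors which are spanned by the product of two
hyperfinite subalgebras. Part (ii) below shows that two abelian subalgebras
suffice in our setting.

\begin{cor}\label{cor6.2}
Let $M$ be as in Theorem \ref{thm5.3}.
\begin{itemize}
\item[(i)] $M$ has uncountably many singular simple masas, no two of which are
unitarily conjugate.
\item[(ii)] There are masas $A,B\subseteq M$ such that the span of $AB$ is
dense in $L^2(M)$. Thus there are Haar unitaries $U_1,U_2\in M$ for which
$\{U_1^jU_2^k\colon j,k\in\bb Z\}$ is total in $L^2(M)$.
\end{itemize}
\end{cor}

\begin{proof}
(i) By \cite[Theorem 0.2]{P19}, this holds in every separable type $\II$ factor
with a simple masa.

(ii) Let $A$ be a simple masa. We may identify $L^2(M)$ with $L^2(Y,\mu)$, for
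a probability measure $\mu$, in such a way that $\cl A=L^\infty(Y,\mu)$. For
$\xi\in L^2(M)$, let $\supp\xi\subseteq Y$ be the set on which $\xi$ is nonzero.
It is enough to find a unitary $u\in M$ with $\mu(\supp u)=1$. Indeed $AuA$ is
then total, so we may take $B=uAu^*$, and each masa is generated by a Haar
unitary.

The unitary group of $M$ is complete in $\|\cdot\|_2$, and the function
$u\mapsto\mu(\supp u)$ is lower semicontinuous on it. By Baire's theorem, it
suffices to show that each of the open sets
$\cl U_n=\{u\colon\mu(\supp u)>1-1/n\}$ is dense. Given unitaries $u_0$ and
$u_1$, write $u_1=u_0e^{ih}$ with $h=h^*\in M$, and let
\[
u_t=u_0e^{ith}=\sum_{j=0}^\infty\frac{(it)^j}{j!}\,u_0h^j .
\]
The series converges absolutely in $L^2(Y,\mu)$ for every $t$, so at almost
every point of $Y$ it defines an entire function of $t$. At almost every point
of $\supp u_0\cup\supp u_1$ this function is not identically zero, and so has
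only countably many zeros. By Fubini's theorem,
$\supp u_t\supseteq\supp u_0\cup\supp u_1$ modulo null sets for almost every
real $t$, and in particular for arbitrarily small $t$. The unitaries are total
in $L^2(M)$, so finitely many of their supports cover a set of measure greater
than $1-1/n$. Using the preceding perturbation once for each of these, we
approximate $u_0$ by members of $\cl U_n$.
\end{proof}

\begin{exm}
For $2\le n<\infty$, the factor $L(\bb F_n)\ovt R$ has no Cartan masa,
\cite{OP}. By Corollary \ref{cor6.1}, it nevertheless has masas with every
possible Puk\'anszky invariant. In $L(\bb F_n)$ itself, no finite set of
integers occurs, \cite{D}. Thus the existence of a simple masa does not pass
from $M\ovt R$ to $M$.\hfill$\square$
\end{exm}

\begin{exm}
If a group $\Gamma$ acts on a McDuff factor $N$ by an outer action, then $N$ is
irreducible and regular in $N\rtimes\Gamma$, so this crossed product has a
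simple masa. With $N=R$ we obtain all of the crossed products $R\rtimes\Gamma$
by outer actions, whose consideration was suggested in
\cite[Problem 5.1.2]{P19}. With $N$ an infinite tensor product, we obtain
$L(G\wr\Gamma)$ for every nontrivial i.c.c.\ group $G$ and every infinite group
$\Gamma$.

These examples need not be McDuff. The conjugation action of $\bb F_2$ on the
nontrivial elements of $G\wr\bb F_2$ has cyclic or trivial stabilizers. Hence
$G\wr\bb F_2$ is not inner amenable, and its factor does not even have property
Gamma, \cite{Ef}. Finally, if $N\subseteq M$ satisfies the hypotheses of
Theorem \ref{thm5.3}, then so does $N\ovt M_1\subseteq M\ovt M_1$ for any
separable type $\II$ factor $M_1$. Thus $L(G\wr\bb F_2)\ovt M_1$ has a simple
masa for every such $M_1$.\hfill$\square$
\end{exm}

\begin{rem}
The proof of Lemma \ref{lem5.1} needs a full matrix algebra commuting with the
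letters, and an abelian algebra would not serve. Our argument therefore does
not decide whether every factor with property Gamma has a simple masa, or
whether $L(\bb F_2\times\bb F_2)$ has one.\hfill$\square$
\end{rem}

\end{document}
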